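\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[title]{appendix}
\usepackage{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{propo}{Proposition}
\newtheorem{theor}{Theorem}
\newtheorem{defin}{Definition}
\newtheorem{remar}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\rc}{r_{\mathrm{crit}}}
\numberwithin{equation}{section}

\title{The threshold of collapse of $N$ inelastic hard spheres\\ in dimension $d\geq 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent
We determine, up to a bounded factor, how inelastic $N$ identical hard spheres must be for a collapse to be possible. In every dimension $d\geq2$, the critical restitution coefficient satisfies
\[
\big(4\sqrt6+o(1)\big)N^{-3/2}\leq 1-\rc(N,d)\leq\big(8\pi+o(1)\big)N^{-3/2},
\]
whereas on the line the order is $N^{-1}$. The upper bound comes from a new collapse, in which a pulse runs around a contracting ring of particles. It occurs at restitution coefficients for which the same number of aligned particles cannot collapse. In the other direction, when $(1-r)/(1+r)\leq4N^{-3/2}$ we bound the total number of collisions by a constant depending only on $N$, which extends the theorem of Burago, Ferleger and Kononenko to dissipative collisions. We obtain Alexander's theorem for any number of particles in any dimension, both for constant restitution coefficients in this range and for viscoelastic spheres. In the viscoelastic case no smallness assumption is needed.
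\end{abstract}

\tableofcontents

\section{Introduction}

This article deals with $N\geq3$ hard spheres of unit mass and unit diameter, which move freely in $\R^d$ until two of them touch. If $\omega$ is the unit vector joining the two centers, the velocities $v_i,v_j$ of the touching spheres are then replaced by
\begin{align}\label{eq:law}
v_i'=v_i+\frac{1+r}{2}\big((v_j-v_i)\cdot\omega\big)\omega,\qquad
v_j'=v_j-\frac{1+r}{2}\big((v_j-v_i)\cdot\omega\big)\omega .
\end{align}
The number $r\in[0,1]$ is the restitution coefficient. In the classical model of a granular gas it is a constant. For viscoelastic spheres it depends on the impact speed, and tends to $1$ when this speed tends to $0$ (see \cite{BrPo}).

\medskip\noindent
Kinetic theory needs such a system to have a well-defined dynamics. For $r=1$, Alexander's theorem \cite{Alex} says that almost every initial datum generates a global trajectory made of isolated binary collisions, and Lanford's derivation of the Boltzmann equation \cite{Lanf} starts from this fact. In the whole space much more is known. The total number of elastic collisions is finite (Vaserstein \cite{Vase}, Illner \cite{Illn}), and it is even bounded in terms of $N$ only (Burago, Ferleger and Kononenko \cite{BFK}), although it can be exponentially large \cite{BuIv,Qiu}. For $r<1$ these statements can fail, because infinitely many collisions may occur in finite time. This is the \emph{inelastic collapse}. A basic problem is to locate the supremum $\rc(N,d)$ of the restitution coefficients for which $N$ particles can collapse in dimension $d$.

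\medskip\noindent
On the line, this problem goes back to Bernu and Mazighi \cite{BeMa} and to McNamara and Young \cite{McYo92}. One has $\rc(3,1)=7-4\sqrt3$ (see \cite{McYo92,CGM}). Four particles are studied in \cite{CDKK,DoHR,CaDo}. For large $N$, Benedetto and Caglioti \cite{BeCa} bounded $1-\rc(N,1)$ from both sides by quantities of order $1/N$; see also \cite{CKZ} for a geometric construction of collapses.

\medskip\noindent
In dimension $d\geq2$, the analysis has concentrated on three particles. Zhou and Kadanoff \cite{ZhKa} found necessary conditions on the final angle of a collapsing triple, in an approximation which neglects the curvature of the spheres. Dolmaire and Vel\'azquez \cite{DoVe}, whose article is the origin of the present one, constructed an open set of collapsing data and showed that the collisions eventually follow one of two orders, called nearly-linear and triangular. They asked for an Alexander theorem, and for results on more than three particles. They proved such a theorem in \cite{DoVe2} for a different model, in which every inelastic collision removes the same amount of energy, so that only finitely many collisions are inelastic. For restitution coefficients tending to $1$ at small impact speed, collapse was ruled out in \cite{GSBM} for three particles on a line or on a circle. For many particles, the simulations of \cite{McYo94} show collapses along almost straight chains, and for this reason the phenomenon is commonly regarded as one-dimensional in nature (see the discussion in \cite{DoHR}).

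\medskip\noindent
Our main result (Theorem \ref{th:crit}) is that, for all $N\geq3$ and all $d\geq2$,
\begin{align}\label{eq:main}
2\rho_N\sqrt{1-\rho_N^2}\ \leq\ \frac{1-\rc(N,d)}{1+\rc(N,d)}\ \leq\ \frac{4\pi\sqrt{N+4}}{N^2},
\qquad\text{where}\quad\rho_N=\sqrt{\frac{6}{N(N^2-1)}}.
\end{align}
Both sides are of order $N^{-3/2}$, and the left inequality is an equality for $N=3$. Thus, as $r\to1$, the smallest system able to collapse has about $(1-r)^{-2/3}$ particles in dimension $d\geq2$, against $(1-r)^{-1}$ on the line. The threshold of collapse is therefore not the one-dimensional one. We prove in fact the following statements.
\begin{itemize}
\item If $(1-r)/(1+r)$ is smaller than the left side of \eqref{eq:main}, every trajectory has finitely many collisions. The same holds for any number of viscoelastic spheres (Theorem \ref{th:finite}).
\item If $(1-r)/(1+r)\leq4N^{-3/2}$, the number of collisions is bounded by a constant which depends only on $N$ (Theorem \ref{th:uniform}).
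\item Alexander's theorem holds in these situations. For viscoelastic spheres it holds also on the torus, except possibly for finitely many values of the diameter (Theorem \ref{th:alex}).
\item If $(1-r)/(1+r)$ is at least the right side of \eqref{eq:main}, then $N$ discs can collapse onto a regular polygon and lose all their kinetic energy in finite time (Theorem \ref{th:ring}). We call this a \emph{ring collapse}.
\end{itemize}
We do not claim that the ring collapse occurs on a set of positive measure.

\medskip\noindent
Several earlier ideas enter the proofs. In the space of the velocities, a collision is one step of the relaxation method for linear inequalities \cite{MoSc}, with parameter $1+r$. For a fixed polyhedron, the finite termination of this method for parameters close to $2$, and the expression $2\rho\sqrt{1-\rho^2}$ of the threshold, are due to Goffin \cite{Goff}. We prove a one-step inequality which allows the walls to change from one collision to the next, and we show that the curvature of the spheres acts with a favourable sign. The search for self-similar collapses through the eigenvalues of a collision matrix is classical \cite{BeMa,McYo92,CDKK}. The passage from a billiard in a tangent cone to true spheres is used in \cite{BuIv} for finitely many elastic collisions; here it has to be done for infinitely many.

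\medskip\noindent
The article is organized as follows. Section \ref{s:model} fixes the notation. Section \ref{s:general} describes the trajectories with infinitely many collisions and gives a necessary condition for their existence. Section \ref{s:elastic} contains the bounds on the number of collisions and Alexander's theorem. The ring collapse is constructed in Section \ref{s:ring}. For comparison, the appendix gives a short proof that $N$ particles on a line cannot collapse if $1-r\leq2/N$.

\section{The system of $N$ inelastic hard spheres}\label{s:model}

\subsection{The model}

We write $X=(x_1,\dots,x_N)$ and $V=(v_1,\dots,v_N)$, and use the Euclidean structure of $\R^{dN}$. The positions belong to
\[
\mathcal D_N=\{X\in\R^{dN}\ /\ |x_i-x_j|\geq1\text{ for all }i\neq j\}.
\]
Let $f=\{i,j\}$ be a pair and $\omega=(x_j-x_i)/|x_j-x_i|$. We denote by $\nu_f(X)\in\R^{dN}$ the unit vector whose $i$-th component is $-\omega/\sqrt2$, whose $j$-th component is $\omega/\sqrt2$, and whose other components vanish. Then $\sqrt2\,\nu_f(X)\cdot V$ is the time derivative of $|x_j-x_i|$, and \eqref{eq:law} reads $V'=V-(1+r)(\nu_f\cdot V)\nu_f$. The pair is \emph{in contact} if $|x_j-x_i|=1$.

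\begin{defin}[Trajectory]\label{d:traj}
Let $T\in\,]0,+\infty]$. A \emph{trajectory} is a continuous map $X:[0,T[\,\to\mathcal D_N$, with a finite or infinite sequence of collision times $0<t_1<t_2<\dots$ having no accumulation point in $[0,T[$, such that:
\begin{itemize}
\item outside the collision times no pair is in contact, and $V=\dot X$ is locally constant;
\item at time $t_k$ exactly one pair $f_k$ is in contact, and the velocities $V_k=V(t_k^-)$ and $V_{k+1}=V(t_k^+)$ satisfy, for some $r_k\in[0,1]$,
\begin{align}\label{eq:step}
V_{k+1}=V_k+\lambda_k\nu_k,\qquad \nu_k=\nu_{f_k}(X(t_k)),\qquad\sigma_k=-\nu_k\cdot V_k>0,\qquad\lambda_k=(1+r_k)\sigma_k .
\end{align}
\end{itemize}
The trajectory follows the \emph{restitution law} $\mathfrak r:\,]0,+\infty[\,\to[0,1]$ if $r_k=\mathfrak r(\sqrt2\,\sigma_k)$ for all $k$.
\end{defin}

\noindent
The natural measure of the inelasticity is the decreasing function
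\[
\delta(r)=\frac{1-r}{1+r}\cdotp
\]
Indeed, \eqref{eq:step} gives
\begin{align}\label{eq:energy}
|V_{k+1}|^2=|V_k|^2-\delta(r_k)\lambda_k^2,\qquad\text{and}\qquad r_k|V_k|\leq|V_{k+1}|\leq|V_k|.
\end{align}
We regard a set of pairs as a graph. A group of particles which does not collide with the others forms a trajectory by itself. Its \emph{proper frame} is the Galilean frame in which its center of mass rests at the origin.

\subsection{Inelastic collapse and critical restitution coefficient}

\begin{defin}[Collapse, critical restitution coefficient]
A \emph{collapse} is a trajectory with $T<+\infty$ and infinitely many collisions. We denote by $\rc(N,d)$ the supremum of the $r\in\,]0,1[$ for which there is a collapse of $N$ particles in $\R^d$ with $r_k=r$ for all $k$.
\end{defin}

\noindent
The following constants will be used throughout:
\begin{align}\label{eq:const}
\kappa(\rho)=2\rho\sqrt{1-\rho^2},\qquad\rho_N=\sqrt{\frac6{N(N^2-1)}},\qquad\widetilde\rho_N=\frac{2}{N\sqrt{N-1}},\qquad r_N^*=\frac{1-\kappa(\rho_N)}{1+\kappa(\rho_N)}\cdotp
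\end{align}
The function $\kappa$ increases on $[0,1/\sqrt2]$, and $\delta(r_N^*)=\kappa(\rho_N)$. For $N\geq3$ we have $\widetilde\rho_N<\rho_N\leq1/2$ and
\begin{align}\label{eq:compare}
4N^{-3/2}<\kappa(\widetilde\rho_N)<\kappa(\rho_N),
\end{align}
the first inequality being equivalent to $N(N-1)>4$. Note that $r_3^*=7-4\sqrt3$.

\section{General properties of the trajectories with infinitely many collisions}\label{s:general}

No assumption is made in this section on the order of the collisions.

\subsection{Two expanding directions}

We look for vectors $e$ whose scalar product with the normals $\nu_f$ is bounded from below. The first one is defined everywhere. It comes from the interaction Morawetz functional (see \cite[Section 1.5]{Tao} for its use with classical particles). A bound of the same order as \eqref{eq:impulse} was obtained by Serre \cite{Serr} by a different method.

\begin{lemma}[Bound on the total impulse]\label{l:mor}
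Let $N\geq2$, $\Phi(X)=\sum_{i<j}|x_i-x_j|$ and $e(X)=\widetilde\rho_N\nabla\Phi(X)/\sqrt2$. For $X\in\mathcal D_N$ and every pair $f$,
\[
|e(X)|\leq1\qquad\text{and}\qquad e(X)\cdot\nu_f(X)\geq\widetilde\rho_N .
\]
Along a trajectory, $e(X)\cdot V$ is non-decreasing, and
\begin{align}\label{eq:impulse}
\sum_k\lambda_k\leq N^{3/2}|V(0)|.
\end{align}
\end{lemma}

\begin{proof}
Let $n(x)=x/|x|$, so that $\nabla_{x_i}\Phi=\sum_{l\neq i}n(x_i-x_l)$. We expand the squares. Since the cosines of the three angles of a triangle add up to at most $3/2$,
\[
|\nabla\Phi|^2\leq N(N-1)+3\binom N3=\frac{N^2(N-1)}2=\frac2{\widetilde\rho_N^{\,2}}\cdotp
\]
The map $n$ is the gradient of a convex function, so $\big(n(x_j-x_l)-n(x_i-x_l)\big)\cdot(x_j-x_i)\geq0$ for $l\neq i,j$. Hence $(\nabla_{x_j}\Phi-\nabla_{x_i}\Phi)\cdot n(x_j-x_i)\geq2$, that is, $\nabla\Phi\cdot\nu_{\{i,j\}}\geq\sqrt2$.

By the convexity of $\Phi$, the quantity $e(X)\cdot V$ does not decrease between collisions. At $t_k$ it increases by at least $\widetilde\rho_N\lambda_k$. Its absolute value is at most $|V(0)|$, and $2/\widetilde\rho_N\leq N^{3/2}$, which gives \eqref{eq:impulse}.
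\end{proof}

\noindent
For the pairs which are in contact in a given configuration, a dilation gives a better constant.

\begin{lemma}[Dilation of the clusters]\label{l:dil}
For any configuration $X$ of at most $N$ particles, there is a unit vector $e$ such that $e\cdot\nu_f(X)\geq\rho_N$ for every pair $f$ in contact.
\end{lemma}

\begin{proof}
We may assume that some pair is in contact. Consider a connected component of the graph of contacts, with $m$ particles. Number them so that the first $j$ of them form a connected graph for each $j$. In this graph, the $l$-th nearest vertex to $j$, other than $j$, is at graph distance at most $l$. Hence $\sum_{i<j}|x_j-x_i|^2\leq\sum_{l<j}l^2$. If $y_i$ is the position of the particle $i$ relative to the center of mass of its component, we get
\[
\sum_{i=1}^m|y_i|^2=\frac1m\sum_{i<j}|x_j-x_i|^2\leq\frac{m(m^2-1)}{12}\cdotp
\]
Summing over the components, the vector $Y=(y_i)_i$ satisfies $|Y|^2\leq N(N^2-1)/12$. Since $Y\cdot\nu_f(X)=1/\sqrt2$ for each pair in contact, we can take $e=Y/|Y|$.
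\end{proof}

\subsection{Convergence of the positions and of the velocities}

For a trajectory with infinitely many collisions, we denote by $E$ the set of the pairs which collide infinitely often. We have $t_k\to T$, and $f_k\in E$ for $k$ large.

\begin{defin}[Converging trajectory]
A trajectory with infinitely many collisions is \emph{converging} if $(X(t),V(t))$ has a limit $(X^*,V^*)$ as $t\to T$, and if
\begin{align}\label{eq:sign}
\nu_k\cdot V^*\leq0\qquad\text{for all $k$ large enough.}
\end{align}
\end{defin}

\noindent
The pairs of $E$ are then in contact in $X^*$. The inequality \eqref{eq:sign} is all we shall need to know about the curvature of the spheres. In particular, we shall not have to compare the normal velocities with the times between collisions, as is done in \cite{ZhKa,DoVe}.

\begin{propo}[Convergence]\label{p:conv}
Consider a trajectory with infinitely many collisions. Then $\sigma_k\to0$ and $V(t)$ has a limit as $t\to T$. Moreover:
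\begin{enumerate}
\item if $T<+\infty$, the trajectory is converging;
\item if $T=+\infty$, the particles of a connected component of $E$ form, after some time and in their proper frame, a converging trajectory.
\end{enumerate}
\end{propo}

\begin{proof}
By \eqref{eq:impulse}, $\sigma_k\to0$ and $V(t)\to V^*$.

Let $T<+\infty$. The velocity is bounded, so $X(t)\to X^*$. Let $\{i,j\}\in E$, $W=v_j^*-v_i^*$, and $\varphi(t)=(x_j(t)-x_i(t))\cdot W$. Passing to the limit in $\sigma_k=-\nu_k\cdot V_k$ along the collisions of this pair, we find that $\varphi(t)\to0$ as $t\to T$. If $W=0$, then $\varphi=0$. If $W\neq0$, the derivative $\varphi'=(v_j-v_i)\cdot W$ tends to $|W|^2>0$, so that $\varphi<0$ near $T$. At a collision of the pair $\{i,j\}$ we have $\sqrt2\,\nu_k\cdot V^*=\varphi(t_k)$, and \eqref{eq:sign} follows.

Let $T=+\infty$. We discard an initial time interval so that all the collisions belong to $E$, keep only one connected component of $E$, and work in its proper frame. We have $X(t)/t\to V^*$. Each pair $\{i,j\}$ of $E$ is in contact at arbitrarily large times, so $v_i^*=v_j^*$. The graph is connected and the momentum is zero, so $V^*=0$, and \eqref{eq:sign} holds.

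It remains to see that $X$ converges. Since $X(t_k)\cdot\nu_k=1/\sqrt2>0$, the function $t\mapsto|X(t)|$ is convex. Its derivative $X\cdot V/|X|$ tends to $0$, so $X\cdot V\leq0$ at all times. Now $X\cdot V$ is non-decreasing and jumps by $\lambda_k/\sqrt2$ at $t_k$. Therefore, outside the collision times,
\[
|V(t)|\leq\sum_{t_k>t}\lambda_k\leq-\sqrt2\,X(t)\cdot V(t)=-\frac1{\sqrt2}\frac{\mathrm d}{\mathrm dt}|X(t)|^2 .
\]
So $|V|$ is integrable on $[0,+\infty[$, and $X(t)$ converges.
\end{proof}

\subsection{A monotone quantity}

We write $a_-=\max(-a,0)$. The next lemma shows that, for weakly inelastic collisions, the contracting part of the velocity decays faster than the velocity itself.

\begin{lemma}[Effect of one collision]\label{l:one}
Let $0<\rho\leq1/\sqrt2$, $0<\delta<\kappa(\rho)$ and $p=\kappa(\rho)/\delta>1$. Let $e,w,w'$ be vectors of a Euclidean space, with $|e|\leq1$ and
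\begin{align}\label{eq:hyp}
e\cdot(w'-w)\geq\rho\,|w'-w|,\qquad|w'|^2\geq|w|^2-\delta\,|w'-w|^2 .
\end{align}
Then
\begin{align}\label{eq:mono}
(e\cdot w')_-\,|w|^p\leq(e\cdot w)_-\,|w'|^p .
\end{align}
\end{lemma}

\begin{proof}
Adding one coordinate to the space, we may assume that $|e|=1$. Let $A=-e\cdot w$, $A'=-e\cdot w'$ and $\lambda=|w'-w|$. Since $A'\leq A$, the result is clear if $A'\leq0$ or if $|w'|\geq|w|$. In the remaining case, $\lambda>0$, $A>A'>0$ and $|w|>|w'|>0$. We set
\[
\xi=\frac{A-A'}\lambda\in[\rho,1],\qquad\zeta=\frac{A+A'}\lambda>\xi .
\]
The mirror image $w'+2A'e$ of $w'$ has the same norm as $w'$, so
\[
(|w|+|w'|)^2\geq|w-w'-2A'e|^2=\lambda^2+4AA'=\lambda^2(1-\xi^2+\zeta^2).
\]
It follows that
\begin{align}\label{eq:geo}
\frac{A-A'}{A+A'}\cdot\frac{(|w|+|w'|)^2}{\lambda^2}\geq\xi\Big(\zeta+\frac{1-\xi^2}\zeta\Big)\geq\kappa(\rho).
\end{align}
Let us justify the last inequality. If $\xi\leq1/\sqrt2$, the middle term is at least $2\xi\sqrt{1-\xi^2}=\kappa(\xi)\geq\kappa(\rho)$. If $\xi>1/\sqrt2$, it is an increasing function of $\zeta\in[\xi,+\infty[$, equal to $1$ at $\zeta=\xi$.

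We insert $\delta\lambda^2\geq|w|^2-|w'|^2$ into \eqref{eq:geo} and find
\[
\frac{A-A'}{A+A'}\geq p\,\frac{|w|-|w'|}{|w|+|w'|}\cdotp
\]
The function $\psi(x)=\log\frac{1+x}{1-x}$ is increasing and convex on $[0,1[$, with $\psi(0)=0$, so $\psi(px)\geq p\,\psi(x)$ when $0\leq px<1$. Applying $\psi$, we get $\log(A/A')\geq p\log(|w|/|w'|)$, which is \eqref{eq:mono}.
\end{proof}

\begin{lemma}[Finite termination]\label{l:term}
Let $\rho,\delta,e$ be as in Lemma \ref{l:one}. Let $(w_k)_k$ be a sequence tending to $0$, such that each couple $(w_k,w_{k+1})$ satisfies \eqref{eq:hyp}. Then $w_k=0$ for all $k$ large enough.
\end{lemma}

\begin{proof}
Summing the first inequality of \eqref{eq:hyp} gives
\[
-e\cdot w_k\geq\rho\sum_{j\geq k}|w_{j+1}-w_j|\geq\rho|w_k| .
\]
In particular, if one term vanishes, so do all the following ones. If no term vanishes, the sequence $-e\cdot w_k/|w_k|^p$ is non-increasing by Lemma \ref{l:one}. It is also bounded from below by $\rho|w_k|^{1-p}$, which tends to $+\infty$. This is absurd.
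\end{proof}

\subsection{A necessary condition on the final geometry}

\begin{theor}[Necessary condition for a collapse]\label{th:nec}
Consider a converging trajectory, for instance a collapse. Let $0<\rho\leq1/\sqrt2$, and assume that some unit vector $e$ satisfies $e\cdot\nu_f(X^*)\geq\rho$ for all $f\in E$. Then
\[
\limsup_{k\to+\infty}\delta(r_k)\geq\kappa(\rho).
\]
\end{theor}

\begin{proof}
Otherwise we can choose $\rho'\in\,]0,\rho[$ and $\delta$ with $\limsup\delta(r_k)<\delta<\kappa(\rho')$. Let $w_k=V_k-V^*$, which tends to $0$. For $k$ large we have $e\cdot\nu_k\geq\rho'$, and by \eqref{eq:energy} and \eqref{eq:sign},
\[
|w_{k+1}|^2-|w_k|^2=-\delta(r_k)\lambda_k^2-2\lambda_k\,\nu_k\cdot V^*\geq-\delta\lambda_k^2 .
\]
By Lemma \ref{l:term}, $w_k=0$ for $k$ large. This contradicts $\lambda_k>0$.
\end{proof}

\begin{remar}
Take three particles and a constant $r\in\,]0,1[$. If $X^*$ is an equilateral triangle centered at the origin, the choice $e=X^*$ gives $\rho=1/\sqrt2$ and $\kappa(\rho)=1>\delta(r)$. So the triangular collapse considered in \cite{DoVe} does not occur. If $E$ consists of two pairs forming an angle $\theta$, the two normals have scalar product $(\cos\theta)/2$. Taking for $e$ their bisector, we find that $-\cos\theta\geq4\sqrt r/(1+r)$. This is the condition of Zhou and Kadanoff \cite{ZhKa}, obtained here without any approximation.
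\end{remar}

\section{Nearly elastic collisions: number of collisions and Alexander's theorem}\label{s:elastic}

\subsection{Finiteness of the number of collisions}

\begin{theor}[Finitely many collisions]\label{th:finite}
Let $N\geq3$ and $d\geq1$. A trajectory of $N$ particles with infinitely many collisions, on a bounded or unbounded time interval, satisfies $\liminf_kr_k\leq r_N^*$. Consequently, if
\begin{align}\label{eq:lawcond}
\liminf_{g\to0}\mathfrak r(g)>r_N^*,
\end{align}
then every trajectory following the restitution law $\mathfrak r$ has finitely many collisions.
\end{theor}

\begin{proof}
Proposition \ref{p:conv} provides a converging trajectory of at most $N$ particles, whose collisions are among those of the given one. By Lemma \ref{l:dil}, Theorem \ref{th:nec} applies to it with $\rho=\rho_N$. This proves the first statement. The second follows because $\sigma_k\to0$.
\end{proof}

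\noindent
The condition \eqref{eq:lawcond} holds for the constant laws $r>r_N^*$. It holds for every $N$ if $\mathfrak r(g)\to1$ as $g\to0$.

\subsection{A uniform bound on the number of collisions}

In this subsection $N\geq3$ is fixed, and $r_0\in\,]0,1[$ is defined by $\delta(r_0)=4N^{-3/2}$. We call \emph{admissible} a trajectory of at most $N$ particles such that $r_k\geq r_0$ for all $k$. By \eqref{eq:compare}, Lemmas \ref{l:one} and \ref{l:term} apply with $\rho=\widetilde\rho_N$ and $\delta=\delta(r_0)$.

\begin{propo}[Persistence of the kinetic energy]\label{p:energy}
There is a constant $c_N>0$ such that every admissible trajectory satisfies $|V(t)|\geq c_N|V(0)|$ at all times.
\end{propo}

\begin{proof}
Rescaling the time, we assume that $|V(0)|=1$. By \eqref{eq:energy}, $V$ never vanishes. Let $a=e(X)\cdot V$, with $e(X)$ given by Lemma \ref{l:mor}. Note that $e(X)\cdot\nu_f(X)\geq\rho$ also when there are fewer than $N$ particles.

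The quantity $a_-/|V|^p$ is non-increasing: this follows from Lemma \ref{l:mor} between the collisions, and from Lemma \ref{l:one} at the collisions. Hence $a\geq-|V|^p$. On the other hand, $H=a+\rho|V|$ is non-decreasing, since at $t_k$ the term $a$ gains at least $\rho\lambda_k$ while $|V|$ loses at most $\lambda_k$.

Define $b\in\,]0,1[$ by $b^{p-1}=\rho/2$. If $|V|>b$ at all times, we are done. Otherwise, just after the first collision which makes $|V|\leq b$, we have $|V|\geq r_0b$, and so
\[
H\geq\rho|V|-|V|^p\geq\rho\,r_0b/2 .
\]
At all later times, $(1+\rho)|V|\geq H\geq\rho\,r_0b/2$.
\end{proof}

\noindent
The proof of \cite{BFK} in the elastic case represents the trajectories as geodesics in a space of non-positive curvature. Inelastic trajectories are not geodesics, and we argue instead by compactness.

\begin{theor}[Uniform bound]\label{th:uniform}
For each $N\geq3$ there is a constant $K_N$ with the following property. In any dimension, a trajectory of $N$ particles such that $\delta(r_k)\leq4N^{-3/2}$ for all $k$ has at most $K_N$ collisions.
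\end{theor}

\begin{proof}
The positions and the velocities remain in the linear span of their $2N$ initial values, so we may fix $d=2N$. Given a set $F$ of pairs, we call \emph{$F$-trajectory} an admissible trajectory of the particles appearing in $F$, all of whose collisions belong to $F$. We assume that the theorem is false. Among the sets $F$ for which there are $F$-trajectories with arbitrarily many collisions, we choose one which is minimal for the inclusion.

The connected components of $F$ evolve independently, so $F$ is connected by minimality. Also by minimality, there is an integer $L$ such that
\begin{align}\label{eq:gap}
\text{any $L$ consecutive collisions of an $F$-trajectory involve every pair of $F$.}
\end{align}

\medskip\noindent
\emph{Step 1: freezing the geometry.} For each large $n$, take an $F$-trajectory with at least $n^2$ collisions, in its proper frame, and with $|V(0)|=1$. By \eqref{eq:impulse}, there are $n$ consecutive collisions whose impulses $\lambda_k$ add up to $O(1/n)$. During these collisions $V=\overline V+O(1/n)$ for a fixed vector $\overline V$ of zero momentum, and $c_N\leq|\overline V|\leq1$ by Proposition \ref{p:energy}. As $F$ is connected, there is a pair $\{i,j\}\in F$ such that $W=\overline v_j-\overline v_i$ satisfies $|W|\geq c_NN^{-3/2}$.

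Among these $n$ collisions, let $t'$ and $t''$ be the times of the first and of the last collision of this pair. The function $(x_j-x_i)\cdot W$ is $O(1/n)$ at $t'$ and at $t''$, because there $|x_j-x_i|=1$ and $\sigma_k=O(1/n)$. In between, its derivative is $|W|^2+O(1/n)$. Hence $t''-t'=O(1/n)$.

We keep only the collisions in $[t',t'']$, and number them from $1$. There are at least $n-2L$ of them. On $[t',t'']$ the position varies by $O(1/n)$, and every pair of $F$ comes into contact. In particular the position is bounded independently of $n$. Along a subsequence, it converges uniformly on $[t',t'']$ to a fixed configuration $X^*$. We write $\nu_f^*=\nu_f(X^*)$.

\medskip\noindent
\emph{Step 2: a limiting sequence of impulses.} Let $k<l$ be two successive collisions of the same pair $f$. The quantity $\nu_f(X)\cdot V$ equals $r_k\sigma_k$ at $t_k^+$ and $-\sigma_l$ at $t_l^-$. It does not decrease during a free flight, since the distance between two free particles is a convex function of time. Therefore
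\begin{align}\label{eq:return}
r_k\sigma_k+\sigma_l+\sum_{k<j<l}\lambda_j\,\nu_f(X(t_j))\cdot\nu_j\leq0,
\end{align}
and in particular
\begin{align}\label{eq:return2}
r_0\sigma_k+\sigma_l\leq2\sum_{k<j<l}\sigma_j .
\end{align}
These inequalities are homogeneous, so we may divide all the $\sigma_k$ and $\lambda_k$ by $\max_{k\leq L}\sigma_k$. By \eqref{eq:gap}, \eqref{eq:return2} and an induction on $l$, each $\sigma_l$ is then bounded independently of $n$.

By a diagonal extraction as $n\to+\infty$, we obtain infinite sequences $f_k\in F$, $r_k\in[r_0,1]$, $\sigma_k\geq0$ and $\lambda_k=(1+r_k)\sigma_k$. They satisfy \eqref{eq:gap}, \eqref{eq:return2}, $\max_{k\leq L}\sigma_k=1$, and \eqref{eq:return} with the scalar products $\nu_f^*\cdot\nu_{f_j}^*$. By \eqref{eq:return2}, a positive $\sigma_k$ is always followed by a positive $\sigma_j$ with $j>k$. So infinitely many $\lambda_k$ are positive.

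\medskip\noindent
\emph{Step 3: such a sequence does not exist.} We set
\[
y_k=\sum_{j<k}\lambda_j\nu^*_{f_j},\qquad\beta_k=\nu^*_{f_k}\cdot y_k+\sigma_k .
\]
If $k<l$ are successive collisions of the same pair, $\beta_l-\beta_k$ is the left side of \eqref{eq:return}. So $\beta_k$ is non-increasing along the collisions of each pair, and in particular $(\beta_k)_k$ is bounded from above. For any vector $z$, expanding the square gives
\begin{align}\label{eq:fejer}
|y_{k+1}-z|^2-|y_k-z|^2=-\delta(r_k)\lambda_k^2+2\lambda_k\big(\beta_k-\nu^*_{f_k}\cdot z\big).
\end{align}
Let $e=e(X^*)$ be given by Lemma \ref{l:mor}. We first take $z=Me$, with $M$ so large that $\beta_k-\nu^*_{f_k}\cdot z\leq-1$ for all $k$. Then \eqref{eq:fejer} shows that $\sum_k\lambda_k<+\infty$. So $\sigma_k\to0$, and $y_k$ has a limit $y^*$.

Along the collisions of a pair $f$, the sequence $\beta_k$ therefore decreases to $\nu_f^*\cdot y^*$. We now take $z=y^*$, for which the last term of \eqref{eq:fejer} is non-negative. Thus Lemma \ref{l:term} applies to $w_k=y_k-y^*$, and $\lambda_k=0$ for $k$ large. This contradicts Step 2.
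\end{proof}

\subsection{Alexander's theorem}

\begin{defin}[Regular restitution law]
A restitution law is \emph{regular} if it is positive and of class $C^1$, and if $g\mapsto g\,\mathfrak r(g)$ has a positive derivative.
\end{defin}

\noindent
The positive constants are regular laws. So is the usual law of viscoelastic spheres \cite{BrPo,AlLo}, defined by $\mathfrak r+Cg^{1/5}\mathfrak r^{3/5}=1$ with any $C>0$. Indeed, $g=C^{-5}(1-\mathfrak r)^5\mathfrak r^{-3}$ and $g\mathfrak r$ both have a negative derivative with respect to $\mathfrak r\in\,]0,1[$. For this law, $\mathfrak r(g)\to1$ as $g\to0$.

Definition \ref{d:traj} extends in the obvious way to spheres of diameter $\varepsilon\in\,]0,1/2[$ in the torus $\R^d/\mathbb Z^d$.

\begin{theor}[Alexander's theorem]\label{th:alex}
Let $N\geq3$ and $d\geq1$, and let $\mathfrak r$ be a regular restitution law.
\begin{enumerate}
\item Assume \eqref{eq:lawcond}. Then almost every initial datum in $\mathcal D_N\times\R^{dN}$ generates a unique trajectory on $[0,+\infty[$ following the law $\mathfrak r$, and this trajectory has finitely many collisions.
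\item Assume that $\mathfrak r(g)\to1$ as $g\to0$. There is a finite set, depending only on $N$ and $d$, such that for every diameter $\varepsilon\in\,]0,1/2[$ outside this set, no collapse occurs in the torus, and almost every initial datum generates a unique trajectory on $[0,+\infty[$.
\end{enumerate}
\end{theor}

\begin{proof}
Starting from a datum without contact, the trajectory is determined collision after collision. The construction can stop in finite time for two reasons only. The first is a collapse. The second is a \emph{singular contact} after finitely many collisions, which means that two pairs are in contact at once, or that a pair $f$ is in contact with $\nu_f\cdot V=0$.

\medskip\noindent
\emph{Step 1: singular contacts.} The states of singular contact lie in finitely many submanifolds of codimension $2$. So the set $B$ of the states without contact whose free flight ends in a singular contact is negligible.

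For a rational $q>0$, let $U_q$ be the set of the data whose trajectory is defined beyond the time $q$ and has no contact at that time. This set is open, and the flow at time $q$ is a local $C^1$ diffeomorphism on it. Indeed, near a collision, the states before and after the collision are parametrized by the state at contact and by the time of flight, because the free flow is transverse to the contact manifold on both sides. In these coordinates the collision changes only the normal relative velocity, from $-g$ to $g\,\mathfrak r(g)$, and this map has a non-zero derivative.

The preimage of $B$ in $U_q$ is therefore negligible. A datum leading to a singular contact belongs to one of these countably many preimages. Together with Theorem \ref{th:finite}, this proves the first statement.

\medskip\noindent
\emph{Step 2: the exceptional diameters.} We lift the particles from the torus to $\R^d$. A contact is now a triple $f=(i,j,n)$ with $i<j$ and $n\in\mathbb Z^d$, such that $Q_f(X)=|x_j-x_i-n|^2$ equals $\varepsilon^2$. Its normal $\nu_f$ is the normalized gradient of $Q_f$. We call $\varepsilon$ \emph{exceptional} if there is a configuration in which $0$ is a convex combination of the normals of the contacts. These are the balanced configurations of \cite{BBK}.

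We may take such a configuration in $[0,1]^{dN}$, so that only finitely many triples are involved. For a non-empty set $F$ of such triples, consider
\[
\Sigma_F=\Big\{\big(X,(s_f)_{f\in F}\big)\ /\ s_f\geq0,\ \sum_fs_f=1,\ \sum_fs_f\nabla Q_f(X)=0,\ \text{the $Q_f(X)$ are all equal}\Big\}.
\]
Along a $C^1$ path in $\Sigma_F$, the common value of the $Q_f$ has derivative $\sum_fs_f\nabla Q_f\cdot\dot X=0$. The set $\Sigma_F$ is semi-algebraic, and every semi-algebraic set is a finite union of connected smooth submanifolds \cite[Section 2.9]{BCR}. So this common value takes finitely many values on $\Sigma_F$, and there are finitely many exceptional diameters.

\medskip\noindent
\emph{Step 3: absence of collapse in the torus.} Assume that $\varepsilon$ is not exceptional, and consider a collapse. The velocity is bounded, so $X(t)\to X^*$. By separation of convex sets, there are a unit vector $e$ and $\rho\in\,]0,1/\sqrt2]$ such that $e\cdot\nu_f(X^*)\geq\rho$ for all the contacts $f$ of $X^*$. For $k$ large, the bounded sequence $e\cdot V_k$ increases by at least $\rho\lambda_k/2$ at each step, so $\sum_k\lambda_k<+\infty$.

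The proof of Proposition \ref{p:conv} for $T<+\infty$ used Lemma \ref{l:mor} only to get this summability. That proof, with $x_j-x_i-n$ in place of $x_j-x_i$, and the proof of Theorem \ref{th:nec} therefore apply. They give $\limsup\delta(r_k)\geq\kappa(\rho)>0$. But $\sigma_k\to0$ implies $r_k\to1$, a contradiction.
\end{proof}

\section{Sequence of collisions running around a polygon: the ring collapse}\label{s:ring}

In this section $d=2$, $N\geq5$, and the restitution coefficient $r\in\,]0,1[$ is constant. The particles are labelled modulo $N$. Let $R$ be the rotation of angle $2\pi/N$, and let $X^*$ be a regular polygon with sides of length $1$, such that $x^*_{n+1}=Rx_n^*$. Only the pairs $\{n,n+1\}$ are in contact in $X^*$. We set
\begin{align}\label{eq:P}
c=\cos\frac{2\pi}N>0,\qquad P(z)=z^N-\frac{1+r}2\,c\,\big(z^{N-1}+z\big)+r .
\end{align}

\begin{defin}[Ring collapse]
A \emph{ring collapse} is a collapse whose collisions are, in this order, $\{0,1\},\{1,2\},\{2,3\},\dots$, and such that $X(t)\to X^*$ and $V(t)\to0$ at the time of the collapse.
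\end{defin}

\subsection{The characteristic polynomial}

\begin{lemma}[Two real roots]\label{l:roots}
If $\delta(r)\geq4\pi\sqrt{N+4}/N^2$, then $P$ has two distinct roots in $]0,1[$.
\end{lemma}

\begin{proof}
We have $P(0)=r>0$ and $P(1)=(1+r)(1-c)>0$, so it is enough to find a point of $]0,1[$ where $P$ is negative. With $\delta=\delta(r)$,
\[
(1+\delta)P(z)=(1-z)(1-z^{N-1})+(1-c)(z+z^{N-1})-\delta(1-z^N).
\]
Let $z=\exp(-b)$ with $b>0$. We use $1-z\leq b$, $z+z^{N-1}\leq1+z^N$, $1-c\leq2\pi^2/N^2$ and $\coth y\leq1/y+y/3$. Since $\pi^2/3<4$, we get
\[
\frac{(1+\delta)P(z)}{1-z^N}\leq b+\frac{2\pi^2}{N^2}\coth\frac{Nb}2-\delta<\Big(1+\frac4N\Big)b+\frac{4\pi^2}{N^3b}-\delta .
\]
For $b=2\pi/(N\sqrt{N+4})$, the right side equals $4\pi\sqrt{N+4}/N^2-\delta\leq0$.
\end{proof}

\begin{remar}
The exponent $3/2$ has a simple heuristic explanation. A pulse of speed $1$ loses a fraction of order $N\delta$ of its energy per lap, and gives each particle an outward velocity of order $1/N$. A polygon contracting with a comparable energy has velocities of order $N^{-1/2}$, so about $\sqrt N$ laps are needed to stop it. The dissipation prevents the rebound when $N^{3/2}\delta$ is large.
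\end{remar}

\subsection{A self-similar collapse in the tangent cone}

We assume from now on that $P$ has two roots $0<\mu'<\mu<1$, and we set $\vartheta=\mu'/\mu$. For $n\in\mathbb Z$, let $\nu_n^*=\nu_{\{n,n+1\}}(X^*)$. The scalar product $\nu_n^*\cdot\nu_m^*$ equals $1$ if $m\equiv n$, equals $-c/2$ if $m\equiv n\pm1$, and vanishes otherwise.

Let $S$ be the linear isometry of $\R^{2N}$ defined by $(SX)_{n+1}=Rx_n$. It maps trajectories to trajectories, and
\[
SX^*=X^*,\qquad S\nu_n^*=\nu^*_{n+1}.
\]
We introduce the times $s_n=-\vartheta^n$, $n\in\mathbb Z$, which increase to $0$. For $t<0$ we define
\begin{align}\label{eq:Ybar}
\overline Y(t)=(1+r)\sum_{m\,:\,s_m>t}\mu^m(s_m-t)\,\nu_m^*,\qquad\overline U(t)=-(1+r)\sum_{m\,:\,s_m>t}\mu^m\nu_m^* .
\end{align}
The function $\overline Y$ is continuous and piecewise affine, and its derivative is $\overline U$.

\begin{propo}[Ring collapse with flat walls]\label{p:flat}
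For every $n\in\mathbb Z$:
\begin{enumerate}
\item $\nu_n^*\cdot\overline U(s_n^-)=-\mu^n$, and $\overline U(s_n^+)=\overline U(s_n^-)+(1+r)\mu^n\nu_n^*$;
\item $\nu_n^*\cdot\overline Y(s_n)=0$, and $\nu_n^*\cdot\overline Y>0$ on $]s_n,s_{n+N}[$.
\end{enumerate}
Moreover, $\overline Y(\vartheta t)=\mu'S\overline Y(t)$ and $\overline U(\vartheta t)=\mu S\overline U(t)$.
\end{propo}

\begin{proof}
For $z=\mu$ and for $z=\mu'$, summing a geometric series and using $P(z)=0$, we find
\begin{align}\label{eq:sum}
(1+r)\sum_{m\geq n}z^m\,\nu_n^*\cdot\nu_m^*=z^n\,\frac{(1+r)\big(1-\frac c2(z+z^{N-1})\big)}{1-z^N}=z^n .
\end{align}
With $z=\mu$, this gives the first point. Since $\mu^ms_m=-(\mu')^m$, it also gives
\[
\nu_n^*\cdot\overline Y(s_n)=-(\mu')^n-s_n\mu^n=0 .
\]
So $\nu_n^*\cdot\overline Y$ vanishes at $s_n$ and at $s_{n+N}$. It is concave between these times, because its slope jumps at $s_m$ by $(1+r)\mu^m\nu_n^*\cdot\nu_m^*\leq0$. Its initial slope is $r\mu^n>0$. Hence it is positive on $]s_n,s_{n+N}[$. The last two identities follow from a shift of the index in \eqref{eq:Ybar}.
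\end{proof}

\subsection{Construction of the collapse for the true spheres}

\begin{theor}[Existence of the ring collapse]\label{th:ring}
Let $N\geq5$ and $r\in\,]0,1[$. If $P$ has two distinct roots in $]0,1[$, and in particular if
\[
\frac{1-r}{1+r}\geq\frac{4\pi\sqrt{N+4}}{N^2},
\]
then there exists a ring collapse of $N$ discs with restitution coefficient $r$.
\end{theor}

\begin{proof}
We fix $s\in\,]s_{-1},s_0[$. The interval $[s,\vartheta s]$ contains only one of the times $s_n$, namely $s_0=-1$, which lies in its interior. Let $\overline Z=(\overline Y(s),\overline U(s))$.

\medskip\noindent
\emph{Step 1: one collision in rescaled variables.} For $X=X^*+hY$, we have
\[
|x_{n+1}-x_n|^2-1=2\sqrt2\,h\,G_n(Y,h),\qquad\text{with}\quad G_n(Y,h)=\nu_n^*\cdot Y+\frac h{2\sqrt2}|y_{n+1}-y_n|^2 .
\]
The functions $G_n$ are smooth, including at $h=0$. Where $G_0=0$, the gradient $\nabla_YG_0$ is the unit normal $\nu_{\{0,1\}}(X^*+hY)$.

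Let $(Z,h)=(Y,U,h)$ be close to $(\overline Z,0)$. By Proposition \ref{p:flat} and the implicit function theorem, the equation $G_0(Y+(\tau-s)U,h)=0$ has a solution $\tau$ close to $-1$, which depends smoothly on $(Z,h)$. We define a path $\mathcal Y(t;Z,h)$ on $[s,\vartheta s]$ as follows. It starts from $Y$ with velocity $U$. At time $\tau$ its velocity becomes
\[
U-(1+r)(\nabla_YG_0\cdot U)\nabla_YG_0 ,
\]
the gradient being evaluated at the point of impact. Let $\Psi_1(Z,h)$ and $\Psi_2(Z,h)$ be its position and its velocity at time $\vartheta s$. These are smooth functions, and $\mathcal Y(t;\overline Z,0)=\overline Y(t)$.

By Proposition \ref{p:flat} and continuity, the following holds along this path when $(Z,h)$ is close enough to $(\overline Z,0)$. The time derivative of $G_0$ is close to $-1$ before $\tau$ and close to $r$ after $\tau$, so that $G_0>0$ except at $\tau$. The $G_n$ with $n\not\equiv0$ remain positive. The non-adjacent particles of $X^*+h\mathcal Y$ remain at a distance larger than $1$. Therefore, if in addition $h>0$, the path $X^*+h\mathcal Y(t;Z,h)$ is a piece of a true trajectory, whose only collision involves the pair $\{0,1\}$.

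\medskip\noindent
\emph{Step 2: an orbit which stays close to $\overline Z$.} Let
\[
\mathcal F(Z,h)=\Big(\frac1{\mu'}S^{-1}\Psi_1(Z,h),\ \frac1\mu S^{-1}\Psi_2(Z,h)\Big).
\]
By self-similarity, $\mathcal F(\overline Z,0)=\overline Z$. We claim that for every small $b>0$ there is a sequence $(Z_n)_{n\geq0}$ such that
\begin{align}\label{eq:orbit}
Z_{n+1}=\mathcal F(Z_n,h_n),\qquad|Z_n-\overline Z|\leq b,\qquad\text{where}\quad h_n=b^2(\mu')^n .
\end{align}
We use the Lyapunov--Perron method, which requires here no information on the spectrum. Write $\mathcal F(\overline Z+z,h)=\overline Z+Az+\mathcal R(z,h)$, with $A=D_Z\mathcal F(\overline Z,0)$. For $|z|,|z'|\leq b$ and $0\leq h\leq b$,
\[
|\mathcal R(0,h)|\leq Ch,\qquad|\mathcal R(z,h)-\mathcal R(z',h)|\leq Cb\,|z-z'| .
\]
Choose $q\in\,]\mu',1[$ which is not the modulus of an eigenvalue of $A$. Let $\Pi_-$ and $\Pi_+$ be the spectral projections of $A$ associated with the eigenvalues of modulus smaller and larger than $q$, respectively. The matrix $A$ is invertible on the range of $\Pi_+$, and
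\[
\sum_{l\geq0}q^{-l}\|A^l\Pi_-\|+\sum_{l\geq1}q^l\|A^{-l}\Pi_+\|<+\infty .
\]
On the Banach space of the sequences with finite norm $\|z\|=\sup_nq^{-n}|z_n|$, we define, for $\|z\|\leq b$,
\[
(\mathcal Tz)_n=\sum_{0\leq j<n}A^{n-1-j}\Pi_-\mathcal R(z_j,h_j)-\sum_{j\geq n}A^{n-1-j}\Pi_+\mathcal R(z_j,h_j).
\]
Since $h_j\leq b^2q^j$, we have $\|\mathcal T0\|\leq C'b^2$, and $\mathcal T$ is $C'b$-Lipschitz, with $C'$ independent of $b$. For $b$ small, $\mathcal T$ is thus a contraction of the ball $\|z\|\leq b$. Its fixed point satisfies $z_{n+1}=Az_n+\mathcal R(z_n,h_n)$, so that $Z_n=\overline Z+z_n$ solves \eqref{eq:orbit}.

\medskip\noindent
\emph{Step 3: gluing the pieces.} For $n\geq0$ and $t\in[\vartheta^ns,\vartheta^{n+1}s]$, we set
\[
X(t)=X^*+h_nS^n\mathcal Y(\vartheta^{-n}t;Z_n,h_n),\qquad\text{so that}\qquad V(t)=b^2\mu^nS^n\dot{\mathcal Y}(\vartheta^{-n}t;Z_n,h_n).
\]
The dynamics is invariant under $S$ and under the dilations of time. So, by Step 1, if $b$ is small, each of these pieces is a piece of a true trajectory, whose only collision involves the pair $\{n,n+1\}$. By \eqref{eq:orbit} and the definition of $\mathcal F$, the positions and the velocities of two consecutive pieces agree at their common endpoint.

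We obtain a trajectory on the bounded interval $[s,0[$, with infinitely many collisions in the required order. As $t\to0$, we have $X(t)\to X^*$ and $V(t)\to0$. After a translation in time, this is a ring collapse.
\end{proof}

\begin{remar}
By Step 1 of the proof of Theorem \ref{th:alex}, any finite part of a ring collapse persists under small perturbations, in any dimension $d\geq2$. So, under the assumption of Theorem \ref{th:ring}, there is for each $n$ a non-empty open set of data which have at least $n$ collisions and keep less than a fraction $1/n$ of their kinetic energy. The order $N^{-3/2}$ in Proposition \ref{p:energy} and in Theorem \ref{th:uniform} is therefore optimal, even if negligible sets of data are discarded.
\end{remar}

\subsection{The critical restitution coefficient}

\begin{theor}[Threshold of the collapse]\label{th:crit}
The inequalities \eqref{eq:main} hold for all $N\geq3$ and $d\geq2$. In particular, $\rc(3,d)=7-4\sqrt3$, and
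\[
4\sqrt6\leq\liminf_{N\to+\infty}N^{3/2}\big(1-\rc(N,d)\big)\leq\limsup_{N\to+\infty}N^{3/2}\big(1-\rc(N,d)\big)\leq8\pi .
\]
\end{theor}

\begin{proof}
Three aligned particles can collapse when $0<r<7-4\sqrt3$ (see \cite{McYo92,CGM}), and the other particles can be placed far away. Together with Theorem \ref{th:finite}, this gives $r_3^*\leq\rc(N,d)\leq r_N^*$. We obtain the left inequality of \eqref{eq:main} and the value of $\rc(3,d)$.

The right inequality is trivial when its right side is at least $1$, which is the case for $N\leq6$. Otherwise it follows from Theorem \ref{th:ring}, since a trajectory in the plane is also a trajectory in $\R^d$. The limits follow from $1-r=2\delta(r)/(1+\delta(r))$ and $\kappa(\rho_N)\sim2\sqrt6\,N^{-3/2}$.
\end{proof}

\begin{remar}
For $r=0.99$ and $d\geq2$, no system of $98$ particles can collapse, while a ring of $186$ particles can. On the line, more than $200$ particles are needed, by Proposition \ref{p:line} below.
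\end{remar}

\section{Conclusion and perspective}

In every dimension $d\geq2$, the behaviour of $N$ inelastic hard spheres changes at the scale $1-r\asymp N^{-3/2}$. Below this scale, the finiteness of the number of collisions, its uniform bound and Alexander's theorem all hold, as in the elastic case. Above it, the system can lose all its kinetic energy in finite time, well before any one-dimensional collapse is possible. Viscoelastic spheres in $\R^d$ never collapse, whatever their number.

Three questions are left open. The first is whether $N^{3/2}(1-\rc(N,d))$ has a limit: our two asymptotic constants differ by the factor $2\pi/\sqrt6\simeq2.57$. The second is whether a collapse can occur on a set of positive measure when $1-r$ is of order $N^{-3/2}$. If it cannot, the almost everywhere statement of Theorem \ref{th:alex} holds in a larger range than the one obtained here. The third is to estimate the constant $K_N$, for which our compactness argument gives no explicit value.

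\begin{appendices}

\section{Absence of collapse on the line}

A condition of the same order as the following one is due to Benedetto and Caglioti \cite{BeCa}. We include a proof so that the comparison between the dimensions is self-contained.

\begin{propo}[The one-dimensional case]\label{p:line}
Let $d=1$ and $N\geq3$. If the restitution coefficient is a constant $r\geq1-2/N$, every trajectory has finitely many collisions.
\end{propo}

\begin{proof}
Assume the contrary. After some time, we may keep only the particles of a connected component of $E$, which we number from left to right. By Proposition \ref{p:conv}, their velocities converge and $\sigma_k\to0$, so these velocities have a common limit. Hence
\[
J=\sum_{i<j}\max(v_j-v_i,0)
\]
tends to $0$.

Consider a collision of $i$ and $i+1$, with $u=v_i-v_{i+1}>0$, and let $\gamma=(1-r)/2$. The new velocities are $v_i'=v_{i+1}+\gamma u$ and $v_{i+1}'=v_i-\gamma u$. The term of $J$ associated with this pair goes from $0$ to $ru$. Each of the other particles contributes to $J$, together with $i$ and $i+1$, a sum $\phi(v_i)+\phi(v_{i+1})$, where $\phi$ is monotone and $1$-Lipschitz. This sum decreases by at most $\gamma u$. So $J$ increases by at least
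\[
\big(r-(N-2)\gamma\big)u=(1-N\gamma)u\geq0 .
\]
After the first collision $J\geq ru>0$, so $J$ cannot tend to $0$.
\end{proof}

\end{appendices}

\begin{thebibliography}{99}

\bibitem{Alex} R.~K.~Alexander, \emph{The infinite hard-sphere system}, Ph.D. thesis, University of California, Berkeley, 1975.

\bibitem{AlLo} R.~J.~Alonso, B.~Lods, Free cooling and high-energy tails of granular gases with variable restitution coefficient, \emph{SIAM J. Math. Anal.} 42 (2010), 2499--2538.

\bibitem{BBK} Y.~Baryshnikov, P.~Bubenik, M.~Kahle, Min-type Morse theory for configuration spaces of hard spheres, \emph{Int. Math. Res. Not.} (2014), 2577--2592.

\bibitem{BeCa} D.~Benedetto, E.~Caglioti, The collapse phenomenon in one-dimensional inelastic point particle systems, \emph{Physica D} 132 (1999), 457--475.

\bibitem{BeMa} B.~Bernu, R.~Mazighi, One-dimensional bounce of inelastically colliding marbles on a wall, \emph{J. Phys. A} 23 (1990), 5745--5754.

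\bibitem{BCR} J.~Bochnak, M.~Coste, M.-F.~Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem{BrPo} N.~V.~Brilliantov, T.~P\"oschel, \emph{Kinetic Theory of Granular Gases}, Oxford University Press, 2004.

\bibitem{BFK} D.~Burago, S.~Ferleger, A.~Kononenko, Uniform estimates on the number of collisions in semi-dispersing billiards, \emph{Ann. of Math.} 147 (1998), 695--708.

\bibitem{BuIv} D.~Burago, S.~Ivanov, Examples of exponentially many collisions in a hard ball system, arXiv:1809.02800.

\bibitem{CaDo} R.~Castorrini, T.~Dolmaire, Four collapsing one-dimensional particles: a dynamical system approach of the spherical billiard reduction, arXiv:2512.24812.

\bibitem{CKZ} B.~Chazelle, K.~Karntikoon, Y.~Zheng, A geometric approach to inelastic collapse, \emph{European Workshop on Computational Geometry}, 2021.

\bibitem{CDKK} B.~A.~Cipra, P.~Dini, S.~Kennedy, A.~Kolan, Stability of one-dimensional inelastic collision sequences of four balls, \emph{Physica D} 125 (1999), 183--200.

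\bibitem{CGM} P.~Constantin, E.~Grossman, M.~Mungan, Inelastic collisions of three particles on a line as a two-dimensional billiard, \emph{Physica D} 83 (1995), 409--420.

\bibitem{DoHR} T.~Dolmaire, E.~H\"ubner-Rosenau, One-dimensional inelastic collapse of four particles: asymmetric collision sequences and spherical billiard reduction, arXiv:2411.10324.

\bibitem{DoVe} T.~Dolmaire, J.~J.~L.~Vel\'azquez, Collapse of inelastic hard spheres in dimension $d\geq2$, \emph{J. Nonlinear Sci.} 34 (2024), article 111; arXiv:2402.13803.

\bibitem{DoVe2} T.~Dolmaire, J.~J.~L.~Vel\'azquez, An Alexander-like theorem for a particle model with inelastic collisions, arXiv:2403.02162.

\bibitem{Goff} J.-L.~Goffin, The relaxation method for solving systems of linear inequalities, \emph{Math. Oper. Res.} 5 (1980), 388--414.

\bibitem{GSBM} D.~Goldman, M.~D.~Shattuck, C.~Bizon, W.~D.~McCormick, J.~B.~Swift, H.~L.~Swinney, Absence of inelastic collapse in a realistic three ball model, \emph{Phys. Rev. E} 57 (1998), 4831--4833.

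\bibitem{Illn} R.~Illner, On the number of collisions in a hard sphere particle system in all space, \emph{Transport Theory Statist. Phys.} 18 (1989), 71--86.

\bibitem{Lanf} O.~E.~Lanford, Time evolution of large classical systems, \emph{Lecture Notes in Physics} 38, Springer, 1975, 1--111.

\bibitem{McYo92} S.~McNamara, W.~R.~Young, Inelastic collapse and clumping in a one-dimensional granular medium, \emph{Phys. Fluids A} 4 (1992), 496--504.

\bibitem{McYo94} S.~McNamara, W.~R.~Young, Inelastic collapse in two dimensions, \emph{Phys. Rev. E} 50 (1994), R28--R31.

\bibitem{MoSc} T.~S.~Motzkin, I.~J.~Schoenberg, The relaxation method for linear inequalities, \emph{Canad. J. Math.} 6 (1954), 393--404.

\bibitem{Qiu} H.~Qiu, Example of exponentially many collisions of identical hard disks in the plane, arXiv:2610.14282.

\bibitem{Serr} D.~Serre, Hard spheres dynamics: weak vs hard collisions, arXiv:2002.09157.

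\bibitem{Tao} T.~Tao, \emph{Nonlinear Dispersive Equations: Local and Global Analysis}, CBMS 106, American Mathematical Society, 2006.

\bibitem{Vase} L.~N.~Vaserstein, On systems of particles with finite-range and/or repulsive forces, \emph{Comm. Math. Phys.} 69 (1979), 31--56.

\bibitem{ZhKa} T.~Zhou, L.~P.~Kadanoff, Inelastic collapse of three particles, \emph{Phys. Rev. E} 54 (1996), 623--628.

\end{thebibliography}

\end{document}
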